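\documentclass[12pt,a4paper,leqno]{amsart}
\usepackage[margin=1.1in]{geometry}
\usepackage{amsmath,amssymb,amsthm}
\newcommand{\Z}{\mathbb{Z}}
\newcommand{\Q}{\mathbb{Q}}
\newcommand{\R}{\mathbb{R}}
\newcommand{\A}{\mathcal{A}}
\newcommand{\LL}{\mathcal{L}}
\newcommand{\XX}{\mathcal{X}}
\newcommand{\RR}{\mathcal{R}}
\newcommand{\OO}{\mathcal{O}}
\newcommand{\fa}{\mathfrak{a}}
\newcommand{\fb}{\mathfrak{b}}
\newcommand{\fc}{\mathfrak{c}}
\newcommand{\fx}{\mathfrak{x}}
\newcommand{\fy}{\mathfrak{y}}
\newcommand{\fS}{\mathfrak{S}}
\newcommand{\Nm}{\mathrm{N}}
\newcommand{\SL}{\mathrm{SL}}
\newcommand{\eps}{\varepsilon}
\newcommand{\bs}{\boldsymbol}
\newcommand{\leg}[2]{\Big(\frac{#1}{#2}\Big)}
\theoremstyle{plain}
\newtheorem{theorem}{Theorem}
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{prop}[theorem]{Proposition}
\theoremstyle{remark}
\newtheorem{remark}{Remark}
\newtheorem{definition}{Definition}
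\numberwithin{equation}{section}

\begin{document}
\title{Quartic forms in many variables represent infinitely many primes}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
We show that if $F$ is an irreducible integral quartic form with no fixed prime divisor and with sufficiently many essential variables, then $|F|$ takes infinitely many prime values. Nothing is assumed about the singular locus. The corresponding theorem in degree three was proved by Pleasants in 1966. Using regularization and the circle method we reduce the problem to finding primes $|\Phi(s,b^2)|$, where $\Phi$ is a binary quadratic form and $(s,b^2)$ lies in a prescribed narrow sector. These primes are produced by a lower bound sieve from Type I and Type II information.
\end{abstract}

\maketitle
\tableofcontents

\section{Introduction}
The conjecture of Bunyakovsky, in its version for several variables, predicts that an irreducible integer polynomial with no fixed prime divisor takes infinitely many prime values up to sign. One expects the problem to become easier when there are many variables, provided that they all really occur. Define the number of \emph{essential variables} of $F$ to be the least $k$ such that $F$ is a polynomial in $k$ rational linear forms. Iwaniec \cite{Iw} proved the conjecture for quadratic polynomials in two essential variables, and Pleasants \cite{Pl} proved it for all cubic polynomials in at least ten essential variables.

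To our knowledge there has been no such theorem in any higher degree. The circle method of Birch \cite{Bi} applies if the singular locus has large codimension, and for quartics Destagnol and Sofos \cite{DS} showed that codimension $25$ suffices. However, a form in arbitrarily many essential variables can be singular in codimension two. An example is
\[
(x_1^2+\cdots+x_n^2)^2+y^4,\qquad n\geq 4,
\]
whose prime values are exactly the primes $a^2+b^4$ of Friedlander and Iwaniec \cite{FI}. Our main result covers all quartic forms in many variables, however singular.

\begin{theorem}\label{main}
There is an absolute constant $n_0$ with the following property. Let $F\in\Z[x_1,\dots,x_n]$ be a quartic form which is irreducible over $\Q$, has no fixed prime divisor, and has at least $n_0$ essential variables. Then there are infinitely many primes of the form $|F(\bs x)|$ with $\bs x\in\Z^n$.
\end{theorem}

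For the most degenerate forms we need the following result.

\begin{theorem}\label{sector}
Let $\Phi$ be a primitive irreducible integral binary quadratic form such that $\Phi(s,1)$ is not always even, and let $\eps_0>0$. Then there are infinitely many primes $|\Phi(s,b^2)|$ with $b$ prime and $b^2\leq\eps_0s$. More precisely, for large $Y$ there are $\gg Y^{3/2}/\log^2Y$ such pairs $(s,b)$ with $s\leq Y$.
\end{theorem}

Without the condition $b^2\leq \eps_0s$ this is known, with an asymptotic formula, by the work of Xiao \cite{Xi}, which generalizes \cite{FI} and the theorem of Heath-Brown and Li \cite{HBL} on $a^2+p^4$. That formula counts both signs of $s$ together, which is not enough for us. For instance, if $Q=x_1^2+3(x_2^2+\cdots+x_n^2)$, then the form $Q^2+3y^4$ requires primes $a^2+3b^4$ with both $a>0$ and $a\equiv1\ (3)$. We therefore prove Theorem \ref{sector} in full, following the overall plan of \cite{FI,HBL,Xi}.

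\begin{remark}
We do not prescribe the sign of $F(\bs x)$, which matters only if $F$ is indefinite. We also make no attempt to compute $n_0$.
\end{remark}

\begin{remark}
Theorem \ref{main} is close to the limit of what can be stated in this generality at present. Its extension to inhomogeneous quartics would give infinitely many primes $a^2+1$, and its extension to sextic forms would give infinitely many primes $a^3+2b^6$. In both cases one substitutes a sum of many squares for $a$.
\end{remark}

\subsection{Sketch of the arguments}
By regularization, in the form given by Cook and Magyar \cite{CM}, we write $F=G(R_1,\dots,R_r)$, where $r$ is bounded and the non-linear forms $R_i$ have large rank. The estimates of Schmidt \cite{Sch} show that the $R_i$ then behave like independent variables, subject to a congruence and to a real condition. As $F$ has many essential variables, some $R_i$ is non-linear.

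There are two cases. In the first, $G$ is linear in a non-linear $R_i$, with a coefficient involving only the linear forms, and we use primes in arithmetic progressions. In the second, $G$ has degree two in the quadratic forms. We then give the linear forms the values $b\bs l$ and the quadratic forms the values $s\bs u+b^2\bs v$, which turns $G$ into $\Phi(s,b^2)$. The congruence holds by homogeneity, and the real condition becomes $b^2\leq\eps_0s$.

For the sequence $\Phi(s,b^2)\asymp X$ we have Type I information up to $X^{3/4-\eta}$. Factoring in a quadratic order brings the Type II sums to the shape
\[
\sum_{w,z\in\Z^2}\alpha_w\beta_z\mathbf 1_{\det(w,z)=b^2},\qquad |z|^2\asymp N,\qquad X^{1/4+\eta}\ll N\ll X^{1/2-\eta}.
\]
We make $\beta$ oscillate by subtracting from the primes an approximation supported on rough numbers. This device is due to Heath-Brown \cite{HB}, and Merikoski \cite{Me} combined it with a lower bound sieve for sequences of the present type. As in \cite{FI}, Cauchy-Schwarz leads to a congruence $b_2^2\equiv\lambda b_1^2\ (\Delta)$. Since $b$ is prime, the non-real characters can be handled by the large sieve, as in \cite{HBL}. The real characters leave the sum $\sum_{d|\Delta}(\lambda/d)$. Small $d$ require the equidistribution of $\beta_z$, and large $d$ require that of $\beta_z$ twisted by the Jacobi symbol of the coordinates of $z$. For intermediate $d$ we replace the argument of \cite{FI} by a short computation of the trace of the cube of a positive semidefinite matrix, averaged over all unimodular lattices.

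Sections \ref{setup2}--\ref{sievesec} contain the proof of Theorem \ref{sector}. Theorem \ref{main} is deduced in Sections \ref{setup1}--\ref{final}, which use only the statement of Theorem \ref{sector}.

\subsection{Notations}
By $n\sim N$ we mean $N<n\leq2N$. We put $e(x):=e^{2\pi ix}$, $P(Z):=\prod_{p<Z}p$ and $\LL:=\log X$. A bound involving $C$ or $\eps$ holds for every fixed $C>0$ or $\eps>0$. Implied constants may depend on these, on $\eta$ and $\eps_0$, and on the forms and fixed smooth weights under consideration.

For $z_i=(u_i,v_i)$ we write $z_1\times z_2:=u_1v_2-u_2v_1$. If $z=(u,v)$ with $u>0$ odd, then $[z]$ denotes the Jacobi symbol $(v/u)$, which vanishes unless $z$ is primitive. The odd part of $|\Delta|$ is $\Delta^\circ$. Arithmetic functions of $\Delta$ are evaluated at $|\Delta|$.

\section{The set-up for Theorem \ref{sector}}\label{setup2}
Let $k:=2|\Phi(1,0)\operatorname{disc}\Phi|$. By the hypotheses there is $s_0\geq0$ with $(\Phi(s_0,1),k)=1$. It is enough to treat $\Phi(ks+s_0t,t)$ in place of $\Phi(s,t)$. We may thus assume that the discriminant $D_\Phi$ is divisible by every prime factor of $2\Phi(1,0)$, and that
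\begin{equation}\label{coprime}
(\Phi(s,t),D_\Phi)=1\quad\text{whenever}\quad(t,D_\Phi)=1.
\end{equation}
We also take $\eps_0$ so small that $|\Phi(s,t)|\asymp s^2$ for $0\leq t\leq\eps_0s$.

Let $S:=X^{1/2}$ and $B:=(\eps_0S)^{1/2}/2$. Until the end of Section \ref{sievesec} the letters $b,b_1,b_2$ denote primes in $(B,2B]$, and $\eta>0$ is a small constant. Fix a non-zero smooth function $\psi\geq0$ supported on $[1,2]$, and define $\A=(a_n)$ and its mass by
\[
a_n:=\sum_{|\Phi(s,b^2)|=n}\psi(s/S),\qquad \XX:=S\int\psi\cdot\sum_b1\asymp X^{3/4}/\LL.
\]
Then $a_n$ is supported on $n\asymp X$, and our goal is to show that $\sum_pa_p\gg\XX/\LL$.

Let $\rho(d)$ be the number of roots of $\Phi(\nu,1)\equiv0\ (d)$. We have $\rho(p)=0$ for $p|D_\Phi$ and $\rho(p)=1+(D_\Phi/p)$ otherwise. Hence
\[
\fS:=\prod_p(1-\rho(p)/p)(1-1/p)^{-1}>0.
\]

\section{Type I information}
\begin{prop}[Type I estimate]\label{typeI}
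We have
\[
\sum_{d\leq X^{3/4-\eta}}\Big|\sum_{n}a_{dn}-\frac{\rho(d)}d\XX\Big|\ll X^{3/4-\eta/3}.
\]
\end{prop}
The argument is that of Fouvry and Iwaniec \cite{FoI}, with the following large sieve inequality from \cite[Proposition 3]{BBDT}.
\begin{lemma}\label{ls}
For any complex numbers $\gamma_m$ we have
\[
\sum_{d\sim D}\sum_{\Phi(\nu,1)\equiv0\,(d)}\Big|\sum_{m\leq M}\gamma_me(m\nu/d)\Big|^2\ll(D+M)\sum_m|\gamma_m|^2.
\]
\end{lemma}

\begin{proof}[Proof of Proposition \ref{typeI}]
If $b\nmid d$, then $d|\Phi(s,b^2)$ means that $s\equiv\nu b^2\ (d)$ for a unique root $\nu$. If $b|d$, then either condition forces both $b|s$ and $d|\Phi(s,b^2)$. There are $O(S)$ pairs with $b|s$. Hence we may count solutions of $s\equiv\nu b^2\ (d)$ for all $d$, with a total error $O(SX^\eps)$.

Let $d\sim D$ and apply Poisson summation in $s$. The zero frequency gives $\rho(d)\XX/d$, and the frequencies $|h|>H:=DX^\eps/S$ are negligible. What remains is
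\[
\int\psi(dx/S)\sum_\nu\sum_{0<|h|\leq H}\sum_be(-hx)e(hb^2\nu/d)\,dx,
\]
where $|x|\ll S/D$. Collecting the terms with $hb^2=m$ gives coefficients $\gamma_m$ with $|m|\ll DX^\eps$ and $\sum|\gamma_m|^2\ll HBX^\eps$. By Cauchy-Schwarz and Lemma \ref{ls}, the sum over $d\sim D$ is
\[
\ll X^{2\eps}S(HB)^{1/2}\ll X^{3\eps}(SBD)^{1/2}\ll X^{3/4-\eta/2+3\eps}.\qedhere
\]
\end{proof}

\section{Type II information: initial reductions}\label{reductions}
Let $R:=\exp(\sqrt{\LL})$ and define
\[
\Lambda'(n):=\mathbf 1_{n\text{ prime}}\log n,\qquad\Lambda^\sharp(n):=\mathbf 1_{(n,P(R))=1}\prod_{p<R}(1-1/p)^{-1}.
\]
Throughout Sections \ref{reductions}--\ref{coeffsec} we assume that
\[
MN=X,\qquad X^{1/4+\eta}\ll N\ll X^{1/2-\eta}.
\]
\begin{prop}[Type II estimate]\label{typeII}
For any bounded coefficients $\alpha(m)$ we have
\[
\sum_{m\sim M}\sum_n\alpha(m)(\Lambda'-\Lambda^\sharp)(n)a_{mn}\ll X^{3/4}\LL^{-C}.
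\]
\end{prop}

We split the proof into two statements, the first of which does not involve $\Phi$. Let $\kappa$ be the indicator function of the numbers $b^2$.

\begin{definition}
Bounded coefficients $\beta_z$, supported on primitive $z\in\Z^2$ with $|z|\ll\sqrt N$, are \emph{balanced} if for every $C$, every convex set $\RR$, every $q\leq\LL^C$ and every $z_0$ we have
\[
\sum_{z\in\RR,\ z\equiv z_0\,(q)}\beta_z\ll N\LL^{-C}.
\]
They are \emph{admissible} if they are supported on vectors $(u,v)$ in a single class modulo $8$ with $u>0$ odd, and both $\beta_z$ and $\beta_z[z]$ are balanced.
\end{definition}

\begin{prop}\label{lattice}
Let $\alpha_w$ be bounded and supported on $w\in\Z^2$ with $|w|\ll\sqrt M$, and let $\beta_z$ be admissible. Then
\[
\sum_{w,z}\alpha_w\beta_z\kappa(w\times z)\ll X^{3/4}\LL^{-C}.
\]
\end{prop}
For given $b$ and primitive $z$ there are $O(\sqrt M/|z|)$ choices of $w$. Hence this sum has $O(X^{3/4})$ non-zero terms.

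Let $\OO$ be the quadratic order of discriminant $D_\Phi$. All ideals below are invertible, and the integral ideals coprime to $D_\Phi$ factor uniquely into primes. Fix integral representatives $\fc$ of the ideal classes, and for $z\in\fc$ put $n(z):=\Nm(z\fc^{-1})$.

By a \emph{piece} of $\fc$ we mean the intersection of a convex cone with a class modulo $8\fc$, together with a basis of $\fc$ in which its elements $z=(u,v)$ have $u$ odd and $u\asymp|z|\asymp n(z)^{1/2}$. The units of $\OO$ have a fundamental domain consisting of finitely many narrow cones on which $n(z)\asymp|z|^2$. For each such cone and each non-zero class modulo $2$, some primitive linear form is positive on the closure of the cone and odd on the class. We may therefore fix finitely many disjoint pieces which together contain exactly one associate of each primitive element of $\fc$.

\begin{prop}\label{coeff}
Fix a piece and constants $c_2>c_1>0$. The coefficients $\LL^{-1}(\Lambda'-\Lambda^\sharp)(n(z))$, restricted to the primitive $z$ in the piece with $c_1\sqrt N\leq u\leq c_2\sqrt N$, are admissible.
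\end{prop}

\subsection{Separation of variables}\label{sep}
Suppose that $\Psi$ is smooth on a fixed neighbourhood of a fixed box, and that its derivatives of order $j$ are $\ll_j\LL^{C_0(j+1)}$. After multiplying by a cutoff we can expand $\Psi$ on the box in a Fourier series $\sum_\theta c(\theta)e(\theta\cdot x)$ with
\[
c(\theta)\ll_j\LL^{C_0(j+1)}(1+|\theta|)^{-j}.
\]
The sum of these bounds over $|\theta|>\LL^{C_0+1}$ is $O(\LL^{-C})$ for $j$ large, and only $\LL^{O(1)}$ terms remain. By partial summation, balanced or admissible coefficients remain so after multiplication by $e(\theta\cdot z/\sqrt N)$ with $|\theta|\leq\LL^{O(1)}$. They also remain so after restriction to a residue class of modulus $\LL^{O(1)}$.

\subsection{Proof that Propositions \ref{lattice} and \ref{coeff} imply Proposition \ref{typeII}}
There is an ideal $\fa=\Z\omega_1+\Z\omega_2$ such that $\gamma=s\omega_1+t\omega_2$ satisfies $\Nm(\gamma\fa^{-1})=|\Phi(s,t)|$. Write $s(\gamma),t(\gamma)$ for the coordinates. The terms with $b|s$ may be removed or restored at a cost $O(SX^\eps)$.

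If $t=b^2$ and $b\nmid s$, then $\gamma\fa^{-1}$ has no rational prime factor, and it is coprime to $D_\Phi$ by \eqref{coprime}. Each divisor $n$ of its norm is therefore the norm of a unique ideal divisor. This divisor is $z\fc^{-1}$ for a unique $\fc$ and a unique primitive $z$ in one of the pieces of $\fc$. Then $\gamma=wz$ with $w\in\fa\fc^{-1}$. It remains to bound, for each piece, the sum
\[
\sum_{w\in\fa\fc^{-1}}\sum_z\alpha(\Nm(w\fc\fa^{-1}))(\Lambda'-\Lambda^\sharp)(n(z))\kappa(t(wz))\psi(s(wz)/S),
\]
where $\alpha$ is supported on $m\sim M$. In the non-zero terms we have $u\asymp\sqrt N$ and $|w|\ll\sqrt M$.

In the basis of the piece, $t(wz)=w^*\times z$ with $w^*\in\Z^2$, and the map $w\mapsto w^*$ is linear and injective. The factor $\psi(s(wz)/S)$ has bounded derivatives as a function of $z/\sqrt N$, uniformly in $w$. We remove it by Section \ref{sep}, absorbing the Fourier coefficients into the coefficient of $w$. Propositions \ref{lattice} and \ref{coeff} then give the claim. \qed

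\section{Sums of Jacobi symbols}
Let $z_1,z_2$ be primitive with $\Delta:=z_1\times z_2\neq0$. There is a unique unit $\lambda$ modulo $\Delta$ such that $z_2\equiv\lambda z_1\ (\Delta)$. The pair is $\SL_2(\Z)$-equivalent to $(1,0),(\lambda,\Delta)$, so that $(\Delta,\lambda)$ determines its orbit. We first need a version of an identity of Friedlander and Iwaniec \cite{FI}.

\begin{lemma}\label{recip}
If $u_1,u_2>0$ are odd and $u_1\equiv u_2\ (8)$, then $(\lambda/\Delta^\circ)=[z_1][z_2]$.
\end{lemma}
\begin{proof}
Let $g=(u_1,u_2)$, $u_i=gr_i$ and $\Delta=g\Delta_1$. Then $\Delta_1=r_1v_2-r_2v_1$ is coprime to $r_1r_2$, and $r_1r_2\equiv1\ (8)$. We have $\lambda v_1\equiv v_2\ (g)$ and $\lambda r_1\equiv r_2\ (\Delta_1)$. Hence by quadratic reciprocity
\[
\leg{\lambda}{\Delta^\circ}=\leg{v_1v_2}{g}\leg{\Delta_1}{r_1r_2}=\leg{v_1v_2}{g}\leg{-r_2v_1}{r_1}\leg{r_1v_2}{r_2}.
\]
Finally $(-r_2/r_1)(r_1/r_2)=1$, since $r_1\equiv r_2\ (4)$.
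\end{proof}

For odd $d\geq1$ and any primitive $z_1,z_2$, define $K_d(z_1,z_2):=(\lambda/d)$ if $z_2\equiv\lambda z_1\ (d)$ for some $\lambda$, and $K_d(z_1,z_2):=0$ otherwise. Proportionality modulo $d$ is an equivalence relation. On the class of $z_0$ we have $K_d(z_1,z_2)=K_d(z_0,z_1)K_d(z_0,z_2)$. Thus $K_d$ is a positive semidefinite kernel, and it is invariant under $\SL_2(\Z)$.

\begin{lemma}\label{trace}
Let $\gamma_z$ be bounded and supported on primitive $z$ with $|z|\ll\sqrt N$. For $1/2\leq D\leq N^{0.51}$ we have
\[
\sum_{d\sim D,\ d\text{ odd}}\langle K_d\gamma,\gamma\rangle\ll N^2\LL D^{-1/6}+N^{1.999}.
\]
\end{lemma}
\begin{proof}
Let $K:=\sum_{d\sim D}K_d$. Let $\mathcal D$ be a disc about the origin, of radius $\asymp\sqrt N$, such that $\frac12\mathcal D$ contains the support of $\gamma$. For $\sigma\in\SL_2(\R)$ let $K^\sigma$ be the restriction of $K$ to the primitive $z$ with $\sigma z\in\mathcal D$. The trace of $(K^\sigma)^3$ is always non-negative. If $\|\sigma\|\leq2$, then it is at least the cube of the norm of $K$ on the support of $\gamma$. It therefore suffices to prove that
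\begin{equation}\label{cube}
\int_{\SL_2(\R)/\SL_2(\Z)}\operatorname{tr}(K^\sigma)^3\,d\sigma\ll N^3\LL^3D^{-1/2}+N^{2.995}.
\end{equation}

Expand the trace as a sum over triples $z_1,z_2,z_3$. Triples of parallel vectors contribute $O(D^3N)$ by Siegel's mean value theorem. The other triples have trivial stabilizer, and by unfolding they contribute
\[
\sum_{\text{orbits}}K(z_1,z_2)K(z_2,z_3)K(z_3,z_1)\operatorname{meas}\{\sigma:\sigma z_1,\sigma z_2,\sigma z_3\in\mathcal D\}.
\]
Two vectors with determinant $\Delta\neq0$ are both mapped into $\mathcal D$ by a set of $\sigma$ of measure $O(N/|\Delta|)$, and this set is empty unless $\Delta\ll N$. Hence the orbits with exactly two parallel vectors contribute $\ll DN\sum_{\Delta}\tau(\Delta)^2\ll DN^2\LL^3$.

For the remaining orbits write
\[
z_2\times z_3=gm_1,\qquad z_3\times z_1=gm_2,\qquad z_1\times z_2=gm_3,
\]
where $g\geq1$ and $(m_1,m_2,m_3)=1$. Then $m_1z_1+m_2z_2+m_3z_3=0$, so by primitivity the $m_i$ are pairwise coprime. Each orbit has a representative $(1,0),(x,gm_3),(y,-gm_2)$. It follows that the orbits with given $g,m_1,m_2,m_3$ correspond to the pairs of units $x,y$ modulo $g$ with
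\[
m_1+m_2x+m_3y\equiv0\ (g).
\]
There are at most $g$ such pairs. Estimating trivially, a given $g$ contributes $\ll N^3\LL^4\tau(g)^3g^{-2}$. We may thus assume that $g\leq N^{1/100}$.

Open the three kernels as sums over $d_i|gm_i$. Write $d_i=h_ik_i$ with $h_i=(d_i,g)$, so that the divisibility condition reads $k_i|m_i$. The product of the three symbols is
\[
\leg{xy}{h_1}\leg{y}{h_2}\leg{x}{h_3}\leg{-m_2m_3}{k_1}\leg{-m_3m_1}{k_2}\leg{-m_1m_2}{k_3}.
\]
Consider first the $d_1$ for which $k_1$ is a square times a divisor of $g$. For these,
\[
\sum_{d_1}\sum_{k_1|m_1}\frac1{|m_1|}\ll\LL\tau(g)^2(g/D)^{1/2}.
\]
They contribute $\ll N^3\LL^3D^{-1/2}\sum_g\tau(g)^4g^{-3/2}$, which is acceptable.

For the other $d_1$ we sum over $m_2$. Fix $g,m_1,m_3$, the $d_i$, and the classes of $m_2,x,y$ modulo $g$. Parametrize $\sigma$ by the pair $(\sigma z_2,\sigma z_3)\in\mathcal D^2$. The resulting measure depends only on $gm_1$ and has mass $O(N/(g|m_1|))$. For a fixed pair, the condition
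\[
\sigma z_1=-(m_2\sigma z_2+m_3\sigma z_3)/m_1\in\mathcal D
\]
restricts $m_2$ to an interval. We are left with the sum of $(m_2/k_1k_3)$ over the non-zero multiples $m_2$ of $k_2$ which lie in an interval and in a class modulo $g$, and which are coprime to $m_1m_3$.

M\"obius inversion splits this into $O(N^\eps)$ sums over progressions with $O(N/k_2)$ terms. On each progression the part of the symbol at the primes dividing $g$ is constant. The rest is a character of modulus at most $4D^2$. It is non-principal by the assumption on $k_1$ and because $(k_1,k_3)=1$. If its modulus has a factor in common with the difference of the progression, then all the terms vanish. Otherwise we use the bound of Burgess \cite{Bu}, by which a non-principal character modulo $q$ has sum $\ll L^{1/2}q^{3/16+\eps}$ over any $L$ consecutive integers. As $k_2\geq D/g$, the sum over $m_2$ is $\ll N^\eps(gN/D)^{1/2}D^{3/8}$. The total is
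\[
\ll N^{\eps}\sum_{g\leq N^{1/100}}(N/g)^2\cdot g^2D\cdot(gN/D)^{1/2}D^{3/8}\ll N^{2.515+\eps}D^{7/8}\ll N^{2.97}.
\]
This proves \eqref{cube}.
\end{proof}

\begin{lemma}\label{Ksum}
For bounded $\gamma',\gamma''$ supported as in Lemma \ref{trace}, the sum
\[
\sum_{d\leq N^{0.51},\ d\text{ odd}}\Big|\sum_{z_1,z_2}\gamma'_{z_1}\gamma''_{z_2}K_d(z_1,z_2)\Big|
\]
is $O(N^2\LL)$. If $\gamma'$ and $\gamma''$ are balanced, then it is $O(N^2\LL^{-C})$.
\end{lemma}
\begin{proof}
By positivity and Cauchy-Schwarz it suffices to bound $\sum_d\langle K_d\gamma,\gamma\rangle$. Lemma \ref{trace} gives the first claim, and also handles $d>\LL^{6C+6}$ in the second. For smaller $d$ we split $z_1$ into classes modulo $d$ and use that $\gamma$ is balanced.
\end{proof}

\section{Proof of Proposition \ref{lattice}}
\begin{lemma}\label{orbits}
Let $z_1,z_2$ run over primitive vectors with $|z_i|\ll\sqrt N$, and let $w$ run over integer vectors with $|w|\ll\sqrt M$.
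\begin{enumerate}
\item[(i)] There are $O((N/\Delta)^4)$ pairs $z_1,z_2$ with given $\Delta\neq0$ and $\lambda$.
\item[(ii)] For given $b_1\neq b_2$ and $\Delta$, there are $O(1)$ triples with $w\times z_i=b_i^2$ and $z_1\times z_2=\Delta$. There are none if $\Delta=0$.
\end{enumerate}
\end{lemma}
\begin{proof}
Any two pairs in (i) are related by an element of $\SL_2(\Z)$, and its entries are $O(N/|\Delta|)$. In (ii), $\Delta=0$ would give $z_2=\pm z_1$, which is impossible. Otherwise
\begin{equation}\label{w}
\Delta w=b_2^2z_1-b_1^2z_2,
\end{equation}
and this defines an integer vector $w$ if and only if
\begin{equation}\label{cong}
b_2^2\equiv\lambda b_1^2\ (\Delta).
\end{equation}
This congruence forces $(b_1b_2,\Delta)=1$ and determines $\lambda$, so all the triples lie in one orbit. The matrices with columns $w/\sqrt M$ and $z_1/\sqrt N$ are bounded and have determinant $\asymp1$. Hence an element of $\SL_2(\Z)$ which relates two of the triples is bounded.
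\end{proof}

\subsection{Application of Cauchy-Schwarz}
Let $\phi\geq0$ be smooth and compactly supported, with $\phi(w/\sqrt M)\geq1$ on the support of $\alpha$. It suffices to show that
\[
U:=\sum_{z_1,z_2}\beta_{z_1}\overline{\beta_{z_2}}\sum_w\phi(w/\sqrt M)\kappa(w\times z_1)\kappa(w\times z_2)\ll NB^2\LL^{-C}.
\]
Write $w\times z_i=b_i^2$, and note that this forces $|w|\asymp\sqrt M$.

Suppose that $b_1=b_2=b$, so that $z_1-z_2$ is parallel to $w$. If $w$ is primitive, then $z_1=z_2$, and there are $O(X^{3/4})$ such terms. Otherwise $w=bw'$ with $w'$ primitive, and for given $b,w'$ each $z_i$ takes $O(B\sqrt{N/M})$ values. This gives $O(BN)$ terms. Both counts are $O(NB^2X^{-\eta})$.

For $b_1\neq b_2$ we eliminate $w$ by \eqref{w}. Fix a large $C_1$ and put $\delta:=\LL^{-C_1}$. Let $\omega(\Delta)\in[0,1]$ be a fixed smooth function of $\Delta/(\delta N)$ which vanishes for $|\Delta|\leq\delta N$ and equals $1$ for $|\Delta|\geq2\delta N$. By Lemma \ref{orbits}(ii), inserting the factor $\omega(\Delta)^2$ costs $O(\delta NB^2)$.

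We apply Section \ref{sep} to $\phi(w/\sqrt M)\omega(\Delta)$, viewed as a function of the $z_i/\sqrt N$ and $b_i/B$. The tail of the series is negligible by Lemma \ref{orbits}(i). Since $C_1$ is arbitrary, it is enough to prove, for fixed $C_1$ and every $C$, that
\begin{equation}\label{goal}
\sum_{z_1,z_2}\beta'_{z_1}\beta''_{z_2}\omega(\Delta)Y(\Delta,\lambda)\ll NB^2\LL^{-C}.
\end{equation}
Here $\beta',\beta''$ are admissible and supported on the same class modulo $8$, and
\[
Y(\Delta,\lambda):=\frac1{\varphi(\Delta)}\sum_{\chi\,(\Delta)}\chi(\lambda)T_1(\chi^2)T_2(\overline\chi^2),\qquad T_i(\chi):=\sum_b\chi(b)e(\theta_ib/B),
\]
with $|\theta_i|\leq\LL^{O(1)}$. In detecting \eqref{cong} by characters we have added terms with $b_1=b_2$. These have $\lambda=1$, so they contribute $O(\delta^{-4}NB)$.

\subsection{Bounding the non-real characters}
Let $E(\Delta,\lambda)$ be the part of $Y(\Delta,\lambda)$ with $\chi^2\neq\chi_0$. There are at most $2\tau(\Delta)$ real characters, so by orthogonality
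\[
\sum_\lambda|E(\Delta,\lambda)|^2\ll\frac{\tau(\Delta)}{\varphi(\Delta)}\sum_{\chi\neq\chi_0}\big(|T_1(\chi)|^4+|T_2(\chi)|^4\big).
\]
We claim that
\[
\sum_{0<\Delta\ll N}\frac1{\varphi(\Delta)}\sum_{\chi\neq\chi_0}|T_i(\chi)|^4\ll B^4\LL^{-C}.
\]
Passing to primitive characters changes $T_i$ by $O(1)$. Conductors up to any fixed power $Q$ of $\LL$ are covered by the Siegel-Walfisz theorem. By the large sieve for $T_i^2$, the larger conductors contribute $\ll\LL^{O(1)}(N+B^2/Q)B^2$. This gives the claim, since $N\ll B^2X^{-\eta}$.

Let $J$ be a large power of $\LL$. For $\tau(\Delta)\leq J$ we use Cauchy-Schwarz. For $\tau(\Delta)>J$ we use the trivial bound $\sum_\lambda|E|\ll\tau(\Delta)B^2$. This gives, for every $C'$,
\[
\sum_{\Delta,\lambda}|E(\Delta,\lambda)|\ll NB^2\big(J^{1/2}\LL^{-C'}+\LL^3/J\big).
\]
By Lemma \ref{orbits}(i) each $(\Delta,\lambda)$ occurs $O(\delta^{-4})$ times in \eqref{goal}. The contribution of $E$ is therefore acceptable.

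\subsection{Bounding the real characters}
As $z_1\equiv z_2\ (8)$, we have $8|\Delta$ and $\lambda\equiv1\ (8)$. The sum of $\chi(\lambda)$ over the real characters is thus $4\sum_{d|\Delta^\circ}\mu^2(d)(\lambda/d)$. Also, $T_i(\chi_0)$ is independent of $\Delta$ up to $O(1)$, and this error contributes $O(NB\LL^{O(1)})$. It remains to prove that
\begin{equation}\label{mainterm}
\sum_{z_1,z_2}\beta'_{z_1}\beta''_{z_2}\frac{\omega(\Delta)}{\varphi(\Delta)}\sum_{d|\Delta^\circ}\mu^2(d)\leg\lambda d\ll N\LL^{-C}.
\end{equation}

Fix a smooth function $\Theta$ which equals $1$ on $[0,1]$ and $0$ on $[2,\infty)$. For the large divisors we write $\Delta^\circ=df$ and $\mu^2(d)=\sum_{j^2|d}\mu(j)$. By Lemma \ref{recip} the inner sum in \eqref{mainterm} equals
\[
\sum_{d}\mu^2(d)\Theta\Big(\frac d{\sqrt N}\Big)K_d(z_1,z_2)+[z_1][z_2]\sum_{j,f}\mu(j)(1-\Theta)\Big(\frac{\Delta^\circ}{f\sqrt N}\Big)K_{fj^2}(z_1,z_2),
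\]
where $d,j,f$ are odd. Only $d,f\ll\sqrt N$ contribute. Next write
\[
|\Delta|=2^\ell\Delta^\circ,\qquad\frac1{\varphi(\Delta)}=\frac1{|\Delta|}\sum_{k|\Delta}\frac{\mu^2(k)}{\varphi(k)}.
\]
Each $\Delta$ arises from $O(\delta^{-4}N)$ pairs. Hence the terms with $\max(j,k,2^\ell)>J$ contribute $\ll\delta^{-5}N\LL^{O(1)}J^{-1/2}$, which is acceptable when $J$ is a large power of $\LL$.

Fix $j,k,2^\ell\leq J$. The conditions $k|\Delta$ and $2^\ell\|\Delta$ are removed by splitting $z_1,z_2$ into classes modulo $2^{\ell+1}k$. The weights
\[
\frac{N\omega(\Delta)}{|\Delta|}\qquad\text{and}\qquad\frac{N\omega(\Delta)}{|\Delta|}(1-\Theta)\Big(\frac{|\Delta|}{2^\ell f\sqrt N}\Big)
\]
satisfy the hypothesis of Section \ref{sep} uniformly in $f$, and we expand them. The tails are negligible by the first part of Lemma \ref{Ksum}. We are left with $\LL^{O(1)}$ sums as in that lemma, each multiplied by $O(\LL^{O(1)}/N)$. Their coefficients are balanced because $\beta'$ and $\beta''$ are admissible. This proves \eqref{mainterm}, and with it Proposition \ref{lattice}. \qed

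\section{Proof of Proposition \ref{coeff}}\label{coeffsec}
We may assume that $\RR$ lies in the part of the cone where $c_1\sqrt N\leq u\leq c_2\sqrt N$. We may also assume that $q$ is divisible by $8D_\Phi$ and by the norms of all the class representatives, and that $z_0$ lies in the class of the piece modulo $8$. If $(n(z_0),q)>1$, then all the terms vanish, so suppose that $(n(z_0),q)=1$. The condition that $z$ is primitive may be dropped, at a cost $O(N\LL/R)$.

Mitsui's prime number theorem \cite{Mi} (see also \cite{Ka}) gives
\[
\sum_{z\in\RR,\ z\equiv z_0\,(q)}\Lambda'(n(z))=\frac{\operatorname{area}(\RR)}{q\varphi(q)}\prod_{p\nmid q}\Big(1-\frac{(D_\Phi/p)}p\Big)+O(N\LL^{-C}).
\]
For $p\nmid q$ the density of $z$ with $p\nmid n(z)$ is $(1-1/p)(1-(D_\Phi/p)/p)$. So the fundamental lemma of the sieve \cite[Chapter 6]{OdC} gives the same formula for $\Lambda^\sharp$. Hence the untwisted coefficients are balanced. With the twist $[z]$ we show that the sums of $\Lambda'$ and $\Lambda^\sharp$ are separately small, by the method used for spins of primes in \cite{FI,Xi}.

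\subsection{Linear sums}
If $\gamma(z)$ is bounded, periodic modulo $m$ and supported on odd $u$, then
\begin{equation}\label{pv}
\sum_{z\in\RR}\gamma(z)[z]\ll mN^{3/4}\LL.
\end{equation}
To see this, fix $u$ and the class of $v$ modulo $m$. By the P\'olya-Vinogradov inequality the sum over $v$ is $O(N^{1/4}\LL)$, unless $u$ is a square times a divisor of $m$. There are only $O(\tau(m)N^{1/4})$ such $u$.

By the fundamental lemma we may replace the indicator function in $\Lambda^\sharp$ by an upper bound sieve of level $N^{1/10}$, with a total absolute error $O(N\LL^{-C})$. Then \eqref{pv} bounds the twisted sum of $\Lambda^\sharp$.

For $\Lambda'$ we pass to the von Mangoldt function of the ideal $z\fc^{-1}$, at a cost $O(N^{1/2+\eps})$. We then apply Vaughan's identity with both parameters equal to $N^{1/20}$. By \eqref{pv}, with partial summation in $v$, the linear sums are $O(N^{0.95+\eps})$.

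\subsection{Bilinear sums}
It remains to save a power of $N$ in
\begin{equation}\label{bil}
\sum_{z\in\RR,\ z\equiv z_0\,(q)}[z]\sum_{z\fc^{-1}=\fx\fy}\alpha(\fx)\beta(\fy).
\end{equation}
Here $\Nm\fx\sim N_1$ and $\Nm\fy\sim N_2$, with $N_1N_2\asymp N$ and $N_1,N_2\gg N^{1/20}$, and the coefficients are $O(N^\eps)$. We may assume that $\fx,\fy$ are coprime to $q$ and have no rational prime factor. Write $\fy=y\fb^{-1}$, where $\fb$ is a class representative and $y$ is primitive and lies in a piece of $\fb$, which we fix. Then $z=xy$ and $\fx=x\fb\fc^{-1}$, with $|x|\ll\sqrt{N_1}$. Each $\fx$ comes from $O(1)$ values of $x$.

We claim that there are signs $\epsilon_x$ such that in every term
\begin{equation}\label{mult}
[xy]=\epsilon_x[y]\leg y{\overline\fx},
\end{equation}
where the last factor is the quadratic residue symbol in $\OO$. Both sides vanish exactly when $\fy$ and $\overline\fx$ have a common factor. For a given $x$, let $y_1\neq y_2$ be values for which they do not vanish. Put $\Delta=y_1\times y_2$ and $m=\Nm\fx$. Then $xy_1\times xy_2=\pm m\Delta$, and $xy_2\equiv\lambda xy_1\ (m\Delta)$ for some integer $\lambda$. Dividing by $x$ gives
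\[
y_2-\lambda y_1\in m\Delta x^{-1}\fc=\Delta\overline\fx\fb.
\]
Thus $y_2\equiv\lambda y_1$ both modulo $\overline\fx$ and modulo $\Delta\fb$. Two applications of Lemma \ref{recip} now give
\[
[xy_1][xy_2]=\leg\lambda m\leg\lambda{\Delta^\circ}=\leg{y_1y_2}{\overline\fx}[y_1][y_2],
\]
which proves \eqref{mult}.

Split $x$ and $y$ into classes modulo $q$, and into squares of sides $N^{-c}\sqrt{N_1}$ and $N^{-c}\sqrt{N_2}$, where $c>0$ is small. The pairs of squares whose product meets the boundary of $\RR$ contribute $O(N^{1-c+\eps})$. By \eqref{mult}, the rest of \eqref{bil} is bounded by $O(q^4N^{4c+\eps})$ sums
\[
\mathcal B:=\sum_{\Nm\fx\sim N_1}\Big|\sum_{|y|\ll\sqrt{N_2}}\gamma_y\leg y\fx\Big|,\qquad|\gamma_y|\leq1.
\]
Let $k=120$ and $Y:=N_2^{k/2}\gg N_1^3$. We apply H\"older's inequality with exponent $k$, combine the $k$ variables $y$ into one, and then apply Cauchy-Schwarz in that variable. This gives
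\[
\mathcal B^{2k}\ll N^\eps N_1^{2k-2}Y^2\sum_{\fx_1,\fx_2}\Big|\sum_y\leg y{\fx_1\fx_2}\Big|,
\]
where $y$ runs over the elements of $\OO$ in a square of side $\asymp Y$. The inner sum is $O(YN_1^2)$ unless $\fx_1\fx_2$ is a square, which happens for $O(N_1^{1+\eps})$ pairs. Hence $\mathcal B\ll N^{1+\eps}N_1^{-1/240}$. This is sufficient if $c$ is small enough. \qed

\section{The sieve argument for Theorem \ref{sector}}\label{sievesec}
Let $Z:=X^{1/4+\eta}$ and $S(\A_d,Z):=\sum_{(n,P(Z))=1}a_{dn}$. A composite $n$ counted by $S(\A,Z)$ can be written as $mp$ with $Z\leq p\leq\sqrt n$. Therefore
\[
\sum_pa_p\geq S(\A,Z)-S_1-S_2,
\]
where, with suitable constants in the ranges,
\[
S_1:=\sum_{\substack{X^{1/2+\eta}<m\ll X^{3/4-\eta}\\(m,P(Z))=1}}\sum_pa_{mp},\qquad S_2:=\sum_{X^{1/2-\eta}\ll p\ll X^{1/2}}S(\A_p,Z).
\]
The lower bound function of the linear sieve \cite[Chapter 12]{OdC} is $2e^\gamma\log(s-1)/s$ for $2\leq s\leq4$. By Proposition \ref{typeI} we may take $s=3+O(\eta)$, which gives
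\[
S(\A,Z)\geq\Big(\frac83\log2+O(\eta)\Big)\frac{\fS\XX}{\LL}.
\]
An upper bound sieve of level $X^{1/5}$ gives $S_2\ll\eta\XX/\LL$.

In $S_1$ we have $\log p=\log(X/m)+O(1)$, so we may weight $p$ by $\Lambda'(p)/\log(X/m)$. By Proposition \ref{typeII} we can replace $\Lambda'$ by $\Lambda^\sharp$. The fundamental lemma with level $X^{\eta/2}$ and Proposition \ref{typeI} then give
\[
S_1=(1+o(1))\fS\XX\sum_m\frac{\rho(m)}{m\log(X/m)},
\]
with $m$ in the same range. Since $m<Z^3$, it has at most two prime factors. As $\rho(p)$ has mean value $1$, the sum over $m$ is $\LL^{-1}(I+O(\eta))$, where
\[
I=\int_{1/2}^{3/4}\frac{1+\log(4x-1)}{x(1-x)}\,dx\leq\log3+\frac43(2\log2-1)<1.62.
\]
Here we used $1/(x(1-x))\leq16/3$ in the term with the logarithm. Since $\frac83\log2>1.84$, for small $\eta$ we obtain $\sum_pa_p\gg\XX/\LL$. This proves Theorem \ref{sector}. \qed

\section{The set-up for Theorem \ref{main}}\label{setup1}
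The \emph{rank} of a rational form of degree at least two is the least $h$ such that the form is a sum of $h$ products of two rational forms of positive degree. Let $\bs R=(R_1,\dots,R_r)$ be integral forms in $n$ variables, of degrees $e_i\in\{1,2,3,4\}$. We call $\bs R$ \emph{$h$-regular} if its linear forms are linearly independent and, for each $e\geq2$, every non-trivial rational combination of its forms of degree $e$ has rank at least $h$. A point is \emph{non-singular} if the Jacobian of $\bs R$ has rank $r$ there.

We use two known results. The first is a case of \cite[Proposition 1]{CM}.

\begin{lemma}\label{reg}
For every non-decreasing function $\mathcal H$ there is $r_0$ such that every rational quartic form can be written as $G(R_1,\dots,R_r)$, where $r\leq r_0$, $G\in\Q[t_1,\dots,t_r]$, and $\bs R$ is $\mathcal H(r)$-regular.
\end{lemma}

The second is the Weyl inequality of Birch \cite[Section 2]{Bi}, combined with Schmidt's bound for the rank \cite[Proposition III]{Sch}. The terms of lower degree disappear in the Weyl differencing, so the estimate is uniform in them.

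\begin{lemma}\label{weyl}
Let $e\geq2$, $m\geq1$, $A\geq1$ and $0<\theta<1$. Let $R_1,\dots,R_m$ be an $h$-regular system of forms of degree $e$, where $h$ is large in terms of $e,m,A,\theta$. Then for all real $\alpha_i$ and all real polynomials $\psi$ of degree less than $e$, either
\[
\sum_{\bs y\in[1,Y]^n}e\Big(\sum_i\alpha_iR_i(\bs y)+\psi(\bs y)\Big)\ll Y^{n-A},
\]
or there is $1\leq q\leq Y^\theta$ with $\|q\alpha_i\|\leq Y^{-e+\theta}$ for all $i$.
\end{lemma}

\section{The arithmetic information for Theorem \ref{main}}
The next proposition is a variant of Schmidt's theorem \cite{Sch}. We include a proof because we need to allow linear forms and to have uniformity in the values.

\begin{prop}[Values of a regular system]\label{values}
There is a non-decreasing function $\mathcal H$ such that every $\mathcal H(r)$-regular system $\bs R$ has the following properties.
\begin{enumerate}
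\item[(i)] The non-linear $R_i$ are algebraically independent on the subspace $V$ where the linear $R_i$ vanish.
\item[(ii)] Let $p_1$ be large in terms of $\bs R$, and let $\bs x_*\in\Z^n$ be non-singular. There is an integer $W$, whose prime factors are the primes up to $p_1$, for which the following holds. For every non-singular $\bs\xi\in\R^n$ there is $\eps_1>0$ such that, for all large $P$, the set $\bs R(\Z^n)$ contains every $\bs t\in\Z^r$ with
\[
|t_iP^{-e_i}-R_i(\bs\xi)|\leq\eps_1\quad(i\leq r)
\]
and with $\bs t\equiv\bs R(b\bs x_*)\ (W)$ for some integer $b$ coprime to $W$.
\end{enumerate}
\end{prop}

For a fixed smooth compactly supported function $\omega$ put
\[
T(\bs\alpha):=\sum_{\bs x\in\Z^n}\omega(\bs x/P)e(\bs\alpha\cdot\bs R(\bs x)).
\]
\begin{lemma}\label{minor}
Let $A\geq1$ and $0<\theta<1/10$. Let $\bs R$ be $h$-regular, where $h$ is large in terms of $r,A,\theta$. If $P$ is large and $|T(\bs\alpha)|\geq P^{n-A}$, then there is $1\leq q\leq P^\theta$ with $\|q\alpha_i\|\leq P^{-e_i+\theta}$ for all $i$.
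\end{lemma}
\begin{proof}
Let $\theta_e:=6^{-e}\theta$. We show for $e=4,3,2,1,0$ that there is $q\leq P^{\theta_e}$ with $\|q\alpha_i\|\leq P^{-e_i+\theta_e}$ whenever $e_i>e$. For $e=4$ take $q=1$. Assume the claim for some $e\geq1$. If no form has degree $e$, there is nothing to prove. Otherwise put $Y:=\lfloor P^{1-\theta_e}\rfloor$. On each class $\bs x=\bs x_0+q\bs y$ the factor
\begin{equation}\label{factor}
\omega(\bs x/P)e\Big(\sum_{e_i>e}\alpha_iR_i(\bs x)\Big)
\end{equation}
agrees with a smooth compactly supported function of $\bs y$ whose derivatives of order $j$ are $O_j(Y^{-j})$.

Suppose that $e\geq2$. Cover the range of $\bs x$ by $O((P/Y)^n)$ disjoint sets $\bs x_0+q[1,Y]^n$. On each of them \eqref{factor} is a combination of linear phases, with coefficients of bounded $\ell^1$ norm. Hence for some $\psi$ of degree less than $e$ we have
\[
\Big|\sum_{\bs y\in[1,Y]^n}e\Big(q^e\sum_{e_i=e}\alpha_iR_i(\bs y)+\psi(\bs y)\Big)\Big|\gg Y^nP^{-A}\geq Y^{n-2A}.
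\]
Lemma \ref{weyl} gives $q'\leq Y^{\theta_e}$ with $\|q'q^e\alpha_i\|\ll P^{-e+5\theta_e}$ for $e_i=e$. The integer $q'q^e$ satisfies the claim for $e-1$.

Suppose that $e=1$. By Poisson summation in $\bs y$, the sum $T(\bs\alpha)$ is negligible unless every coefficient of $q\sum_{e_i=1}\alpha_iR_i$ is within $P^{-1+2\theta_1}$ of an integer. The linear forms are independent. Multiplying $q$ by the absolute value of a non-zero maximal minor of their matrix gives the claim for $e=0$.
\end{proof}

\begin{proof}[Proof of Proposition \ref{values}]
Choose $\mathcal H$ so that Lemma \ref{minor} applies with $\theta=1/(2r+10)$ and $A=4r+3$. For $(\bs a,q)=1$ put
\[
\Gamma(\bs a/q):=q^{-n}\sum_{\bs x\,(q)}e(\bs a\cdot\bs R(\bs x)/q).
\]
If $q$ is large and $P=q^{1/(2\theta)}$, then $\bs a/q$ has no approximation of the kind in Lemma \ref{minor}. On the other hand, Poisson summation gives $T(\bs a/q)=P^n\Gamma(\bs a/q)\int\omega+O(P^{-C})$. Taking any $\omega$ with non-zero integral, we find that
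\begin{equation}\label{complete}
\Gamma(\bs a/q)\ll q^{-r-2}.
\end{equation}
It follows that $\bs R:\mathbb F_p^n\to\mathbb F_p^r$ is surjective for all large $p$. An integral polynomial relation between the non-linear forms on $V$ must therefore vanish at every point modulo every large prime. So it is zero, which proves (i).

For (ii), let $\omega\geq0$ be positive at $\bs\xi$ and supported on non-singular points. The image of $\omega(\bs x)\,d\bs x$ under $\bs R$ has a smooth compactly supported density $\mathcal J$, with $\mathcal J(\bs R(\bs\xi))>0$. Its Fourier transform
\[
\mathcal I(\bs\beta):=\int\omega(\bs x)e(\bs\beta\cdot\bs R(\bs x))\,d\bs x
\]
decays rapidly. Take as major arcs the points $\alpha_i=a_i/q+\beta_iP^{-e_i}$ with $q\leq P^\theta$ and $|\beta_i|\leq P^\theta$. They are disjoint and have total measure $\ll P^{-E+(2r+1)\theta}$, where $E:=\sum e_i\leq4r$. On them
\[
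T(\bs\alpha)=P^n\Gamma(\bs a/q)\mathcal I(\bs\beta)+O(P^{n-1+2\theta}).
\]
Elsewhere $|T(\bs\alpha)|\leq P^{n-E-3}$, by Lemma \ref{minor}. Hence, uniformly in $\bs t\in\Z^r$,
\begin{equation}\label{asymp}
\sum_{\bs R(\bs x)=\bs t}\omega(\bs x/P)=P^{n-E}\Big(\mathcal J\big((t_iP^{-e_i})_i\big)\prod_p\sigma_p(\bs t)+o(1)\Big),
\end{equation}
where
\[
\sigma_p(\bs t):=\sum_{j\geq0}\ \sum_{\substack{\bs a\,(p^j)\\(\bs a,p^j)=1}}\Gamma(\bs a/p^j)e(-\bs a\cdot\bs t/p^j)
\]
is the $p$-adic density of solutions.

By \eqref{complete}, $\sigma_p$ is continuous on $\Z_p^r$ and equals $1+O(p^{-2})$ uniformly. So the product over $p>p_1$ is at least $1/2$. By Hensel's lemma $\sigma_p(\bs R(\bs x_*))>0$. Moreover, $\sigma_p$ is invariant under $t_i\mapsto b^{e_i}t_i$ for $b\in\Z_p^\times$. Therefore, if $W$ contains high enough powers of the primes up to $p_1$, the product over $p\leq p_1$ is $\gg1$ on the classes in (ii). The claim now follows from \eqref{asymp}.
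\end{proof}

\section{Proof of Theorem \ref{main}}\label{final}
Let $\mathcal H$ be as in Proposition \ref{values}, let $r_0$ be as in Lemma \ref{reg}, and put $n_0:=r_0+1$. Write $F=G(\bs R)$ and give $t_i$ the weight $e_i$. We may assume that $G$ is homogeneous of weight $4$ and involves every $t_i$. Since $F$ has more than $r_0$ essential variables, some $e_i\geq2$. The polynomial $G$ is irreducible, because its factors are weighted homogeneous and a factorization would give one of $F$.

Take $p_1$ as in Proposition \ref{values}(ii), and larger than $2$ and the denominators in $G$. Let $W_0$ be the product of the primes up to $p_1$. By (i) and the Jacobian criterion, the non-singular points of $V$ form a non-empty Zariski open subset of $V$. In particular, every residue class in $\Z^n$ contains a non-singular point. As $F$ has no fixed prime divisor, we may choose a non-singular $\bs x_*\in\Z^n$ with $(F(\bs x_*),W_0)=1$.

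Let $W$ be given by (ii), enlarged so that $(W/W_0)G$ has integer coefficients. Put $\bs t_*:=\bs R(\bs x_*)$. The polynomial
\[
G_*(\bs k):=G(\bs t_*+W\bs k)
\]
has integer coefficients and is congruent to $F(\bs x_*)$ modulo $W_0$. For $p\nmid W$ its values modulo $p$ include those of $F$. Hence $G_*$ has no fixed prime divisor.

\subsection{The linear case}
Suppose that one of the following holds.
\begin{enumerate}
\item[(a)] Some variable, say $t_1$, has weight $3$ or $4$.
\item[(b)] All weights are at most $2$, and no monomial of $G$ is a product of two variables of weight $2$. In this case let $t_1$ have weight $2$.
\end{enumerate}
Then $G=G_1t_1+G_2$, where $G_2$ does not involve $t_1$ and $G_1\neq0$ involves only variables of weight $1$. Since $G$ is irreducible, the integer polynomials $WG_1(\bs t_*+W\bs k)$ and $G_*(\bs k)$ are coprime over $\Q$.

By the theorem of Ekedahl and Poonen \cite[Theorem 3.1]{Po}, two such polynomials take coprime values on a set of density $\prod_p(1-c_pp^{-r})$, where $c_p$ is the number of their common zeros modulo $p$. Here $c_p<p^r$ and $c_p\ll p^{r-2}$, so the density is positive. We may thus fix $\bs v\equiv\bs t_*\ (W)$ such that $a:=WG_1(\bs v)$ is non-zero and coprime to $G(\bs v)$.

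Fix a non-singular $\bs\xi\in V$ and let $P$ be large. Choose $\bs t\equiv\bs v\ (aW)$ with $t_i=v_i$ if $e_i=1$, and $t_i=P^{e_i}R_i(\bs\xi)+O(1)$ if $e_i\geq2$. By Proposition \ref{values}(ii), for some $c>0$ all the vectors $\bs t+(Wj,0,\dots,0)$ with $|j|\leq cP^{e_1}$ are values of $\bs R$. Hence $F$ represents all the integers
\[
G(\bs t)+aj,\qquad|j|\leq cP^{e_1},
\]
and $G(\bs t)\equiv G(\bs v)\ (a)$.

We have $G(\bs t)\ll P^4$ in case (a) and $G(\bs t)\ll P^2$ in case (b). So for arbitrarily large $Y$, the form $F$ represents every member of a fixed reduced class in an interval of length $\gg Y^{3/4}$ inside $[-Y,Y]$. For large $x$, every fixed reduced class contains a prime in $[x,x+x^{2/3}]$ (see \cite{PPS}, for instance). Therefore $|F|$ takes arbitrarily large prime values.

\subsection{The quadratic case}
In the remaining case all weights are $1$ or $2$. Write $\bs t=(\bs q,\bs y)$, where $\bs q$ consists of the variables of weight $2$. The quadratic form $f(\bs q):=G(\bs q,\bs0)$ is non-zero. By Proposition \ref{values}(i) there is a non-singular $\bs\xi\in V\cap W\Z^n$ such that $\bs R(\bs\xi)=(\bs u,\bs0)$ with $f(\bs u)\neq0$. Note that $W|\bs u$.

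Every monomial of $G$ has even degree in $\bs y$. Hence for each integer vector $(\bs v,\bs l)\equiv\bs t_*\ (W)$ there is a binary quadratic form $\Phi$ with
\[
\Phi(s,b^2)=G(s\bs u+b^2\bs v,b\bs l).
\]
Its coefficients are integers, because those of $G_*$ are and $W|\bs u$. We have $\Phi(1,0)=f(\bs u)$, and $\Phi(0,1)=G(\bs v,\bs l)$ is odd. Since $G_*$ has no fixed prime divisor, we can restrict $(\bs v,\bs l)$ to a smaller residue class on which these two coefficients are coprime. Then $\Phi$ is primitive.

The polynomial $G(s\bs u+\bs v,\bs l)$ is irreducible in $\Q[s,\bs v,\bs l]$, being the composition of $G$ with a surjective linear map. It has degree two in $s$. By Hilbert's irreducibility theorem, our residue class contains a vector $(\bs v,\bs l)$ for which $\Phi$ is irreducible. We fix such a vector.

Apply Theorem \ref{sector} with a small $\eps_0$. By its quantitative form there are pairs $(s,b)$ with $b$ an arbitrarily large prime, $b^2\leq\eps_0s$, and $|\Phi(s,b^2)|\asymp s^2$ prime. For such a pair put
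\[
\bs t:=(s\bs u+b^2\bs v,b\bs l),\qquad P:=\sqrt s.
\]
Then $(b,W)=1$ and
\[
\bs t\equiv(b^2\bs v,b\bs l)\equiv\bs R(b\bs x_*)\ (W),\qquad t_iP^{-e_i}=R_i(\bs\xi)+O(\eps_0^{1/2}),
\]
where the implied constant depends only on $\bs v$ and $\bs l$. If $\eps_0$ is small enough, Proposition \ref{values}(ii) provides $\bs x\in\Z^n$ with $\bs R(\bs x)=\bs t$. Thus $|F(\bs x)|=|\Phi(s,b^2)|$ is prime, and Theorem \ref{main} follows. \qed

\begin{thebibliography}{99}
\bibitem{BBDT} A. Balog, V. Blomer, C. Dartyge and G. Tenenbaum. Friable values of binary forms. \emph{Comment. Math. Helv.} 87 (2012), 639--667.
\bibitem{Bi} B. J. Birch. Forms in many variables. \emph{Proc. Roy. Soc. London Ser. A} 265 (1962), 245--263.
\bibitem{Bu} D. A. Burgess. On character sums and $L$-series. II. \emph{Proc. London Math. Soc.} 13 (1963), 524--536.
\bibitem{CM} B. Cook and \'A. Magyar. Diophantine equations in the primes. \emph{Invent. Math.} 198 (2014), 701--737.
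\bibitem{DS} K. Destagnol and E. Sofos. Rational points and prime values of polynomials in moderately many variables. arXiv:1801.03082.
\bibitem{FoI} \'E. Fouvry and H. Iwaniec. Gaussian primes. \emph{Acta Arith.} 79 (1997), 249--287.
\bibitem{FI} J. Friedlander and H. Iwaniec. The polynomial $X^2+Y^4$ captures its primes. \emph{Ann. of Math.} 148 (1998), 945--1040.
\bibitem{OdC} J. Friedlander and H. Iwaniec. \emph{Opera de Cribro}. American Mathematical Society, 2010.
\bibitem{HB} D. R. Heath-Brown. Primes represented by $x^3+2y^3$. \emph{Acta Math.} 186 (2001), 1--84.
\bibitem{HBL} D. R. Heath-Brown and X. Li. Prime values of $a^2+p^4$. \emph{Invent. Math.} 208 (2017), 441--499.
\bibitem{Iw} H. Iwaniec. Primes represented by quadratic polynomials in two variables. \emph{Acta Arith.} 24 (1974), 435--459.
\bibitem{Ka} W. Kai. Notes on Mitsui's Prime Number Theorem with Siegel zeros. arXiv:2209.11816.
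\bibitem{Me} J. Merikoski. The polynomials $X^2+(Y^2+1)^2$ and $X^2+(Y^3+Z^3)^2$ also capture their primes. arXiv preprint, 2021.
\bibitem{Mi} T. Mitsui. Generalized prime number theorem. \emph{Jpn. J. Math.} 26 (1956), 1--42.
\bibitem{PPS} A. Perelli, J. Pintz and S. Salerno. Bombieri's theorem in short intervals. \emph{Ann. Scuola Norm. Sup. Pisa Cl. Sci.} 11 (1984), 529--539.
\bibitem{Pl} P. A. B. Pleasants. The representation of primes by quadratic and cubic polynomials. \emph{Acta Arith.} 12 (1966), 131--163.
\bibitem{Po} B. Poonen. Squarefree values of multivariable polynomials. \emph{Duke Math. J.} 118 (2003), 353--373.
\bibitem{Sch} W. M. Schmidt. The density of integer points on homogeneous varieties. \emph{Acta Math.} 154 (1985), 243--296.
\bibitem{Xi} S. Y. Xiao. Prime values of $f(a,b^2)$ and $f(a,p^2)$, $f$ quadratic. arXiv:2111.04136.
\end{thebibliography}
\end{document}
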